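# List recovery of random linear and Reed–Solomon codes: doubly exponential lists and polynomial alphabets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an entropy inequality for linear forms with algebraically independent coefficients. It implies that random linear and random Reed–Solomon codes of any constant rate, over large fields, are list recoverable up to capacity for all input list sizes $\ell\le 2^{2^{\delta n}}$. The output size is polynomial in $\ell$, with exponent arbitrarily close to optimal, and the doubly exponential range is best possible. In dimension $k$, the output size is nearly equal to the counting bound for all $\ell\le2^{\delta n/k}$. This closes the gap left by Hair and Sahai. The inequality also shows that $\Theta(k\log N)$ projections determine any $N$ points in $\mathbb R^k$, settling the order of growth in a problem of Matoušek, Přívětivý and Škovroň. By a separate argument, when $n\ge\operatorname{poly}(\ell)$, random linear codes achieve polynomial output size over alphabets of size polynomial in $\ell$.

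## 1. Introduction

A code $C\subseteq\mathbb F_q^n$ is *$(1-\theta,\ell,L)$-list recoverable* if, for all sets $S_1,\dots,S_n$ of size at most $\ell$, at most $L$ codewords $c$ satisfy $c_i\in S_i$ for at least $\theta n$ indices $i$.

A *random linear* $[n,k]$ code is a uniformly random $k$-dimensional subspace. A *random Reed–Solomon* code evaluates the polynomials of degree less than $k$ at $n$ uniformly random distinct points. Logarithms and entropies are natural unless a base is shown.

### 1.1 Previous results

**Constant rate.** Brakensiek, Chen, Dhar and Zhang [BCDZ] proved that, for *constant* $\ell$, random linear and random Reed–Solomon codes of rate $R$ are $(1-R-\varepsilon,\ell,L)$-list recoverable with
$$L=(\ell/(R+\varepsilon))^{O(1+R/\varepsilon)}.$$
Every linear code needs $L\ge\ell^{\Omega(R/\varepsilon)}$ [CZ, LiS]. Folded Reed–Solomon codes, which are linear only over a subfield, handle larger $\ell$ by increasing the folding. For random linear or Reed–Solomon codes of constant rate, we know of no earlier polynomial bound when $\ell\ge n$.

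**Alphabet size.** For random linear codes, [BCDZ] requires $q\ge\ell^{\Omega(L/\varepsilon)}$ and asks whether smaller alphabets suffice. For $q=\ell^{O(1/\varepsilon)}$, Li and Shagrithaya [LiS] obtained $L=(\ell/\varepsilon)^{O(\ell/\varepsilon)}$, and Rudra and Wootters [RW] obtained bounds quasipolynomial in $\ell$.

**Large input lists.** Counting shows that $L$ cannot be much smaller than $\ell/\theta$. Hair and Sahai [HS] achieved $L=(1+\beta)\ell/\theta$ for random linear codes of *fixed dimension* over large prime fields, for $\ell\le2^{\delta n/\log n}$. They showed that this bound fails at $\ell=2^{O(n)}$. For Reed–Solomon codes, [GLSTW] gives $L=O(\ell/\theta)$ at rate about $\theta/\sqrt\ell$.

**Projections.** Let $m_k(N)$ be the least number of linear forms on $\mathbb R^k$ whose multisets of values determine every multiset of $N$ points. Matoušek, Přívětivý and Škovroň [MPŠ] proved $m_2(N)=O(\log N\log\log N)$. Building on [HS], Lester and Sørensen [LeS] proved $m_k(N)=O(k\log N\log\log N)$. In the other direction, $m_k(N)>(k-1)\log_2N$ [DWTLB, Theorem 5].

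### 1.2 New results

Theorems 1 and 2 hold for both random linear and random Reed–Solomon $[n,k]$ codes over $\mathbb F_q$, in every characteristic.

**Theorem 1 (all rates).** Fix $R,\gamma>0$ and $\theta\le1$ with $R+\gamma<\theta$, and put
$$L(\ell)=(\ell/\theta)^{\theta/(\theta-R-\gamma)}.$$
There is $\delta>0$ such that the following holds for all large $n$. Let $k\le Rn$, $\ell_0\le2^{2^{\delta n}}$, $N=\lfloor L(\ell_0)\rfloor+1$ and $q\ge n^2N^{9N/\gamma}$. With probability at least $1-2^{-n}$, the code is $(1-\theta,\ell,L(\ell))$-list recoverable for every $\ell\le\ell_0$.

**Theorem 2 (the counting bound).** Let $\beta,\theta\in(0,1]$ and $N=\lfloor3\ell_0/\theta\rfloor$. Suppose that
$$\log N\le\frac{\beta\theta n}{140k}\qquad\text{and}\qquad q\ge n^2N^{48N/(\beta\theta)}.$$
With probability at least $1-2^{-n}$, the code is $(1-\theta,\ell,(1+\beta)\ell/\theta)$-list recoverable for every $\ell\le\ell_0$.

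Section 6 shows that the exponent $\theta/(\theta-R)$ and the ranges $2^{2^{\Theta(n)}}$ and $2^{\Theta(n/k)}$ are optimal among all linear codes over large fields.

**Theorem 3 (polynomial alphabets).** Let $\ell\ge2$, $R,\gamma>0$ and $R+2\gamma\le\theta\le1$. Suppose that $n\ge(\ell/\gamma)^{10}$, $k\le Rn$ and $q\ge(\ell/\gamma)^{70/\gamma}$. With probability at least $1-2^{-n}$, a random linear $[n,k]$ code over $\mathbb F_q$ is
$$\left(1-\theta,\ \ell,\ (2\ell/\theta)^{\theta/(\theta-R-\gamma)}\right)\text{-list recoverable}.$$

Taking $\theta=R+\varepsilon$ and $\gamma=\varepsilon/2$ gives the list size of [BCDZ] with $q=(\ell/\varepsilon)^{O(1/\varepsilon)}$. This answers their question about smaller alphabets, and reaches their target $\ell^{O(1/\varepsilon)}$ whenever $\ell\ge\varepsilon^{-\Omega(1)}$.

**Theorem 4 (projections).** For $k,N\ge2$, almost every choice of at least $(k+12\log k+28)\log_2(2N)$ linear forms determines every multiset of $N$ points in $\mathbb R^k$. Hence $m_k(N)=\Theta(k\log N)$, and
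$$m_k(N)=(1+o(1))\,k\log_2N\qquad\text{as }k,N\to\infty.$$
In the plane, $30\log_2(2N)$ forms suffice.

Section 6 also gives a short counterexample to a conjecture of Chen and Zhang on the exact list-recovery radius.

Like [HS], Theorems 1 and 2 need fields at least exponential in the output list size. Theorem 3 instead needs $n\ge\operatorname{poly}(\ell)$. We do not know whether both restrictions can be removed at once.

### 1.3 The entropy inequality

Let $F\subseteq\mathbb K$ be fields. Linear forms $\lambda_i(x)=\sum_{j=0}^{k-1}\lambda_{ij}x_j$ on $\mathbb K^k$, for $i\in[n]$, are called *generic* in either of two cases:

- all the $\lambda_{ij}$ are algebraically independent over $F$;
- $\lambda_{ij}=t_i^j$, where $t_1,\dots,t_n$ are algebraically independent over $F$.

A *configuration* consists of a finite set $\Omega$ with the uniform measure, a map $X:\Omega\to\mathbb K^k$, and partitions $P_1,\dots,P_n$ of $\Omega$ such that $\lambda_i(X)$ is constant on each part of $P_i$. The map $X$ need not be injective. The configuration has *width at most $M$* if every part has at most $M$ elements. We regard $P_i$ as the random variable that records the part.

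**Theorem 5.** For generic forms and $0<\varepsilon\le1$, every configuration of width at most $M$ satisfies
$$\sum_{i=1}^nH(X\mid P_i)\le\Lambda_\varepsilon(k,M)\,H(X),$$
where
$$\Lambda_\varepsilon(k,M)=(1+\varepsilon)(k-1)+\bigl(5+2\log(1/\varepsilon)\bigr)\bigl(5+\log\log(eM)\bigr).$$

The coefficient depends on neither $n$ nor $|\Omega|$.

The proof removes one variable $t_n$ at a time, by revealing the coefficients of $X$ as a polynomial in $t_n$. The other $n-1$ terms split exactly under the chain rule. We charge the remaining term $H(X\mid P_n)$ to the decrease of a potential. Section 2 proves the information-theoretic lemma needed for this, and Section 3 supplies the algebra.

The use of entropy for list recovery follows [BCDZ]. Treating multiplication by a transcendental as a shift of coefficients is familiar from work on sums of dilates [CL].

## 2. A lemma on random sequences

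Fix $M\ge1$ and $0<\varepsilon\le1$. Put
$$B=\log(eM),\qquad\kappa=3+2\log(1/\varepsilon).$$
Let $\phi(u)=u\log(e/u)$ for $0\le u\le1$ and $\phi(u)=1$ for $u\ge1$. Let $\psi(u)=B\phi(u/B)$. Both functions are nondecreasing and concave, and
$$\psi(u)-u\psi'(u)=\min(u,B)\qquad(u>0).\tag{1}$$
For a finitely supported random variable $Y$ with law $\mu$, define
$$r(Y)=1-\max_y\mu(y),\qquad\Psi(Y)=\phi(r(Y))+\mathbb E\,\psi(-\log\mu(Y)).$$

**Lemma 6.** $0\le\Psi(Y)\le(5+\log B)H(Y)$.

*Proof.* Write $r=r(Y)$, $H=H(Y)$ and $a=-\log\mu(Y)$. We may assume $r>0$. Fix a most likely outcome, the mode.

We always have $a\ge r$, so $r\le H$. The outcomes other than the mode have total mass $r$, so $r\log(1/r)\le H$. Thus $\phi(r)\le2H$.

Next, $\psi(a)\le a\log(eB)+a\log_+(1/a)$. Away from the mode we have $a\ge\log2$, so these outcomes contribute at most $H$ to $\mathbb E[a\log_+(1/a)]$. At the mode, $(1-r)a\le r$ and $a\ge r$, so it contributes at most $r\log(1/r)\le H$. Adding these bounds proves the lemma. ∎

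**Lemma 7.** Let $Y$ have law $\mu$. Let $\nu\ge0$ have total mass at most $1$ and be positive on the support of $\mu$. With $a=-\log\mu(Y)$ and $b=-\log\nu(Y)$,
$$\mathbb E(b-\kappa a)_+\le(1+\varepsilon)\,\mathbb E(b-a).$$

*Proof.* Put $w=\nu(Y)/\mu(Y)$ and $f(w)=w-1-\log w\ge0$. Since $\mathbb Ew\le1$, we have $0\le\mathbb Ef(w)\le\mathbb E(b-a)$.

Let $S$ be the event $b>\kappa a$, and let $s$ be its probability. Then $\mathbb E[1_Sa]\ge s\log(1/s)\ge s(1-s)$, so
$$\mathbb E(b-\kappa a)_+\le\mathbb E(b-a)+\mathbb E[1_{S^c}\log w]-(\kappa-1)s(1-s).$$
If $s\le1/2$, the middle term is at most $\mathbb E[1_{S^c}(w-1)]\le s\le(\kappa-1)s(1-s)$.

If $s>1/2$, use $\log w-\varepsilon f(w)\le\log(1+1/\varepsilon)$, which follows by evaluating the left side at its maximum $w=1+1/\varepsilon$. The middle term is then at most
$$\varepsilon\,\mathbb E(b-a)+(1-s)\log(1+1/\varepsilon)\le\varepsilon\,\mathbb E(b-a)+(\kappa-1)s(1-s).\qquad∎$$

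Now let $X=(X_1,\dots,X_h)$ be a random sequence on a finite uniform space $\Omega$, with law $\mu$. A *node at level $d$* is a prefix $v=x_{<d}$ of probability $\mu(v)>0$, where $1\le d\le h$. Write $X_v$ for $X_d$ conditioned on $X_{<d}=v$.

At each node, let $\nu(\cdot\mid v)$ be a nonnegative function of total mass at most $1$ that is positive on the support of $X_v$. Define
$$a_d(x)=-\log\mu(x_d\mid x_{<d}),\qquad b_d(x)=-\log\nu(x_d\mid x_{<d}),$$
$$G=\mathbb E\sum_d(b_d-a_d),\qquad\Delta=\sum_v\mu(v)\Psi(X_v)-\Psi(X).$$
We write $a_{>d}$ and $b_{>d}$ for the sums over indices greater than $d$.

**Lemma 8.** Let $P$ partition $\Omega$ into parts of size at most $M$. Suppose that for every part $E$, every $d$, and every node $v$ at level $d$,
$$\sum_{x\in X(E):\ x_{<d}=v}e^{-b_{>d}(x)}\le1.\tag{2}$$
Then
$$H(X\mid P)\le(1+\varepsilon)G+(\kappa+2)\Delta.$$

Condition (2) says that, once the part is known, any one symbol can be omitted from a description of $X$. We will omit the most expensive symbol and pay for naming its position.

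*Proof.* We may assume that $X$ is not constant. Write $\Delta=\Delta_0+\Delta_1$ according to the two terms of $\Psi$.

*Step 1: a lower bound on $\Delta_0$.* Put $r_v=r(X_v)$. Starting from the empty prefix, repeatedly append a most likely symbol. This gives nodes $v_1,\dots,v_h$, called the *spine*, and a full sequence $x^*$. Put
$$p_d=\mu(v_d)r_{v_d},\qquad\rho=1-\mu(x^*)=\sum_dp_d.$$
Then $\rho\ge r(X)>0$, and $\rho\ge r_{v_d}$ for every $d$.

Set $u_v=r_v/\rho$ on the spine and $u_v=r_v$ off it, so that $0\le u_v\le1$. Omitting nodes with $r_v=0$, define the nonnegative quantities
$$\sigma=\sum_{v\text{ off the spine}}\mu(v)r_v,\qquad W=\sum_v\mu(v)r_v\log(1/u_v).$$
Direct substitution gives
$$\sum_v\mu(v)u_v=1+\sigma,\qquad\sum_v\mu(v)\phi(r_v)=\phi(\rho)+\sigma+W.$$
Since $\phi$ is nondecreasing,
$$\Delta_0\ge\sigma+W.\tag{3}$$

*Step 2: a lower bound on $\Delta_1$.* Let $D=D(x)$ be an index maximizing $a_d(x)$. We have $-\log\mu(x)=\sum_da_d$. By concavity,
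$$\psi\Bigl(\sum_da_d\Bigr)\le\psi(a_D)+\psi'(a_D)\sum_{d\ne D}a_d\le\psi(a_D)+\sum_{d\ne D,\ a_d>0}a_d\psi'(a_d).$$
By (1),
$$\Delta_1\ge\mathbb E\sum_{d\ne D}\min(a_d,B).\tag{4}$$

*Step 3: a code for $X$ given $P$.* Define
$$Q(x)=\sum_d\mu(x_{<d})\,u_{x_{<d}}\,e^{-b_{>d}(x)}.$$
By (2), $\sum_{x\in X(E)}Q(x)\le1+\sigma$ for every part $E$.

Let $\pi$ be the conditional probability of the observed value of $X$ given the observed part. Then $\pi\ge1/M$ and $\mathbb E[Q(X)/\pi]\le1+\sigma$. We have both $-\log\pi\le B-1$ and $\log(Q/\pi)\le Q/\pi-1$, so
$$-\log\pi\le\min(B,-\log Q(X))+Q(X)/\pi-1.$$
Taking expectations gives
$$H(X\mid P)\le\sigma+\mathbb E\min(B,-\log Q(X)).\tag{5}$$
Put $g=\sum_d(b_d-\kappa a_d)_+$. Lemma 7, applied at each node, gives $\mathbb Eg\le(1+\varepsilon)G$.

*Step 4: sequences $x\ne x^*$.* Keeping only the term $d=D$ in $Q(x)$ gives
$$\min(B,-\log Q(x))\le\log(1/u_{x_{<D}})+g(x)+\kappa\sum_{d\ne D}\min(a_d,B).\tag{6}$$
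The symbol at which $x$ leaves the spine has conditional probability at most $1/2$. Hence $a_D\ge\log2$.

At a node $v$ of level $d$, the conditional probability that $a_d\ge\log2$ is at most $2r_v$. Indeed, it equals $r_v$ when $r_v<1/2$, and otherwise it is at most $1\le2r_v$. Therefore
$$\mathbb E\bigl[1_{X\ne x^*}\log(1/u_{X_{<D}})\bigr]\le2W.\tag{7}$$

*Step 5: the sequence $x^*$.* Here $Q(x^*)=\sum_d(p_d/\rho)e^{-b_{>d}(x^*)}$. Jensen's inequality gives
$$-\log Q(x^*)\le g(x^*)+\kappa\sum_d\frac{p_d}{\rho}\,a_{>d}(x^*).$$
Since $\mu(x^*_{\le d})\le1-r_{v_d}$,
$$\mu(x^*)\,a_{>d}(x^*)=\mu(x^*)\log\frac{\mu(x^*_{\le d})}{\mu(x^*)}\le\mu(x^*_{\le d})-\mu(x^*)\le\rho-r_{v_d}\le\rho\log\frac1{u_{v_d}}.$$
Consequently
$$-\mu(x^*)\log Q(x^*)\le\mu(x^*)g(x^*)+\kappa W.\tag{8}$$

Combining (4)–(8) yields
$$H(X\mid P)\le\sigma+(\kappa+2)W+\kappa\Delta_1+(1+\varepsilon)G.$$
The lemma follows from (3) and $\Delta_1\ge0$. ∎

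## 3. Proof of Theorem 5

Let $\tau$ be the tuple of algebraically independent parameters. Since $F(\tau)$ is infinite, some $F(\tau)$-linear map $\mathbb K\to F(\tau)$ is injective on the finitely many coordinates of the values of $X$. Apply this map coordinatewise and clear denominators. The result is a configuration with the same entropies. We may therefore assume that $X$ takes values in $F[\tau]^k$.

### 3.1 Reed–Solomon forms

View $X$ as a polynomial in $z$ of degree less than $k$ over $F[t_1,\dots,t_n]$, so that $\lambda_i(X)=X(t_i)$. For such a polynomial $Y$, let $Y^{\ge j}$ be its tuple of coefficients of $z^j,\dots,z^{k-1}$, and define $Y^{>j}$ similarly. Put
$$\Phi(X)=\sum_{j=1}^{k-1}H(X^{\ge j}),$$
$$\Pi(X)=(1+\varepsilon)\Phi(X)+(\kappa+2)\bigl[(5+\log B)H(X)-\Psi(X)\bigr].$$
Lemma 6 and the bound $\Phi(X)\le(k-1)H(X)$ give $0\le\Pi(X)\le\Lambda_\varepsilon(k,M)H(X)$. We prove by induction on $n$ that
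$$\sum_{i=1}^nH(X\mid P_i)\le\Pi(X).\tag{9}$$
For $n=0$ this is the nonnegativity of $\Pi$. For $n\ge1$, choose $h$ large enough and expand
$$X=\sum_{d=1}^hX_d\,t_n^{h-d},\qquad X_d=\sum_{j=0}^{k-1}X_{d,j}z^j,\qquad X_{d,j}\in F[t_1,\dots,t_{n-1}].$$
We use the notation of Section 2 for the sequence $(X_1,\dots,X_h)$.

**The first $n-1$ partitions.** For $i<n$, the value $X_d(t_i)$ is a coefficient of $X(t_i)$ as a polynomial in $t_n$. It is therefore constant on the parts of $P_i$. So at each node $v$, the variable $X_v$ and the restrictions of $P_1,\dots,P_{n-1}$ to $\{X_{<d}=v\}$ form a configuration of width at most $M$.

The chain rule and the induction hypothesis give
$$\sum_{i<n}H(X\mid P_i)\le\sum_v\mu(v)\Pi(X_v)=\Pi(X)-(1+\varepsilon)\Gamma-(\kappa+2)\Delta,\tag{10}$$
where
$$\Gamma=\Phi(X)-\sum_v\mu(v)\Phi(X_v).$$

**The last partition.** Define
$$\nu(x_d\mid x_{<d})=\prod_{j=0}^{k-1}\Pr\bigl(X_{d,j}=x_{d,j}\ \big|\ X_{<d}^{\ge j}=x_{<d}^{\ge j},\ X_d^{>j}=x_d^{>j}\bigr),\tag{11}$$
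where a factor is zero if its conditioning event is null. This has total mass at most $1$ and is positive on the required support. The factor for the entry $(d,j)$ depends only on entries $(d',j')$ with $d'\le d$ and $j'\ge j$.

We verify (2) for $P_n$. Fix a part $E$ and a node $v$ at level $d$. The part determines $X(t_n)$, and hence the sum of the entries $X_{d',j'}$ on every diagonal $d'-j'=\text{constant}$.

Generate an array extending $v$ by performing the following two steps for $j=k-1,k-2,\dots,0$.

1. Compute $x_{d,j}$ from its diagonal sum. Every other entry on that diagonal either belongs to $v$ or has second index greater than $j$, so it is already known.
2. For $d'=d+1,\dots,h$ in order, sample $x_{d',j}$ from its conditional law in (11). All conditioning entries are already known. Abort if the conditioning event is null.

Each $x\in X(E)$ with prefix $v$ is generated with probability exactly $e^{-b_{>d}(x)}$. This proves (2).

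Finally, the chain rule gives
$$\begin{aligned}
G&=\sum_{d,j}I\bigl(X_{d,j};X_{<d}\mid X_{<d}^{\ge j},X_d^{>j}\bigr)\\
&\le\sum_{d,j}I\bigl(X_d^{\ge j};X_{<d}\mid X_{<d}^{\ge j}\bigr)\\
&=\sum_{j=0}^{k-1}\Bigl[H(X^{\ge j})-\sum_dH(X_d^{\ge j}\mid X_{<d})\Bigr]=\Gamma,
\end{aligned}$$
because the term $j=0$ in the last sum vanishes. Lemma 8 now yields $H(X\mid P_n)\le(1+\varepsilon)\Gamma+(\kappa+2)\Delta$. Adding (10) proves (9).

### 3.2 Forms with independent coefficients

Apply the injective substitution $\lambda_{ij}\mapsto t_i^j+y_{ij}$, where the $t_i$ and $y_{ij}$ are new independent variables. List the monomials in $y$ as $m_1,m_2,\dots$ in order of nondecreasing degree, and write $X=\sum_dX_dm_d$ with $X_d\in F[t]^k$.

Suppose two outcomes lie in the same part of $P_i$ and have the same $X_{<d}$. The difference $w$ of their values satisfies $\sum_j(t_i^j+y_{ij})w_j=0$ and contains no monomial earlier than $m_d$. Taking the coefficient of $m_d$ shows that the two outcomes have the same value of $X_d(t_i)$.

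Thus, conditionally on any value of $X_{<d}$, the variable $X_d$ gives a Reed–Solomon configuration of width at most $M$. By Section 3.1,
$$\sum_iH(X_d\mid P_i,X_{<d})\le\Lambda_\varepsilon(k,M)\,H(X_d\mid X_{<d}).$$
Summing over $d$ completes the proof of Theorem 5. ∎

## 4. Proofs of Theorems 1, 2 and 4

### 4.1 Projections

*Proof of Theorem 4.* Almost every choice of $n$ real forms is generic over $\mathbb Q$. Suppose two different multisets of size $N$ have the same projections. Cancel their common points. Let $\Omega$ index the remaining points of both, with multiplicity, and let $X$ give their positions.

Each form gives a perfect matching $P_i$ between the two multisets, pairing points with equal projections. Matched points are distinct, so $H(X\mid P_i)=\log2$. Theorem 5 gives
$$n\le\Lambda_\varepsilon(k,2)\log_2(2N).$$
Now use $\Lambda_{1/k}(k,2)<k+12\log k+28$ and $\Lambda_1(2,2)<30$. The asymptotic statements follow from the lower bound quoted in Section 1.1. ∎

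### 4.2 Transfer to finite fields

The next lemma uses the repeated-deletion idea of Guo and Zhang [GZ].

**Lemma 9.** Let $Z\subseteq(\mathbb F_q^c)^n$ and let $0\le s\le n$ be an integer. Suppose that for every $J\subseteq[n]$ with $|J|<s$, some nonzero polynomial vanishes on $Z$, involves only the blocks of variables outside $J$, and has degree at most $D$ in each block. Then $Z$ has density at most $(nD/q)^s$.

*Proof.* Induct on $s$, the case $s=0$ being trivial. Take the polynomial $f$ for $J=\varnothing$. Put $a\in Z$ in $Z_i$ if $i$ is the first index for which substituting $a_1,\dots,a_i$ makes $f$ the zero polynomial.

Fix all blocks except the $i$th. By the Schwartz–Zippel lemma, at most a $D/q$ fraction of the choices of $a_i$ give a point of $Z_i$. The projection of $Z$ that forgets block $i$ satisfies the hypothesis with $s-1$. So $Z_i$ has density at most $(D/q)(nD/q)^{s-1}$. Sum over $i$. ∎

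**Proposition 10.** Let $N\ge2$, let $\varepsilon,\eta\in(0,1]$, and let $q\ge n^2N^{3N/\eta}$. For either random code ensemble, the following holds with probability at least $1-2^{-n}$. For every $M$, every configuration of $L\le N$ distinct messages with width at most $M$ satisfies
$$\sum_iH(X\mid P_i)\le\Lambda_\varepsilon(k,M)\log L+\eta n\log M.\tag{12}$$

*Proof.* First choose the coordinate forms, or the evaluation points, independently and uniformly.

For injective $X$, a violation of (12) depends only on $L$ and the partitions of $[L]$. There are at most $N^{Nn+1}$ such patterns. Fix a violating pattern, and let $Z$ be the set of parameter values for which distinct messages realize it.

Let $|J|<\lceil\eta n\rceil$. Replacing $P_i$ by the partition into singletons for all $i\in J$ lowers the left side of (12) by at most $\eta n\log M$. The resulting pattern therefore violates Theorem 5.

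Over the rational function field $\mathbb F_q(\tau)$, consider the linear system
$$\lambda_i(f_u-f_v)=0\qquad(i\notin J,\ u,v\text{ in the same part of }P_i)$$
in the unknown messages $f_1,\dots,f_L$. At most $L$ equations are needed for each $i$. By Theorem 5, no solution has all $f_u$ distinct. The field is infinite, so there is one pair $u\ne v$ with $f_u=f_v$ in every solution.

Let $g$ be a nonzero minor of the system of maximum size. It involves only blocks outside $J$ and has degree at most $kN$ in each. By Cramer's rule, every coordinate of $g\cdot(f_u-f_v)$ is a combination of the equations with polynomial coefficients. Hence $g$ vanishes on $Z$.

By Lemma 9, $Z$ has density at most $(nkN/q)^{\eta n}\le N^{n-3Nn}$. The union bound over patterns gives failure probability at most $N^{1+n-2Nn}\le4^{-n}$.

Finally, condition on the generator matrix having full rank, or on the evaluation points being distinct. Each event has probability at least $1/2$ and yields the stated ensemble. ∎

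### 4.3 From lists to partitions

**Lemma 11.** Let $X$ be uniform on $L$ messages whose codewords each agree with lists $S_i$ of size at most $\ell$ in at least $\theta n$ coordinates. Suppose $T=\theta L/\ell\ge1$. Let $P_i$ consist of the nonempty fibres of $\lambda_i$ over $S_i$, together with singletons for the other messages. Then
$$\sum_iH(X\mid P_i)\ge\theta n\log T.$$
The same bound holds for suitable refinements of width at most $8T$.

*Proof.* We have $L\cdot H(X\mid P_i)=\sum_{E\in P_i}|E|\log|E|$. There are at most $n\ell$ fibres, of total size at least $\theta nL=n\ell T$. A fibre of size $s$ contributes
$$s\log s\ge s\log T+s-T.$$
Summing over the fibres proves the first claim.

For the second, put $m=\lceil eT\rceil$, so that $2m\le8T$. Split each fibre of size $s>2m$ into parts with sizes between $m$ and $2m$. It still contributes at least $s\log m\ge s\log T+s$. ∎

*Proof of Theorem 1.* Apply Proposition 10 with $\varepsilon=\eta=\gamma/3$. We have $\log\log(eN)\le\delta n+O(1)$. So for small enough $\delta$ and large $n$,
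$$\Lambda_\varepsilon(k,N)+\eta n\le(R+\gamma)n.$$
If list recovery fails for some $\ell\le\ell_0$, take $L=\lfloor L(\ell)\rfloor+1\le N$ agreeing codewords. Lemma 11 and (12), with $M=L$, give
$$\theta\log(\theta L/\ell)\le(R+\gamma)\log L.$$
This rearranges to $L\le L(\ell)$, a contradiction. ∎

*Proof of Theorem 2.* Apply Proposition 10 with $\varepsilon=1$ and $\eta=\beta\theta/16$. If list recovery fails, take $L=\lfloor(1+\beta)\ell/\theta\rfloor+1\le N$ agreeing codewords. Then $1+\beta<T\le3$, so Lemma 11 gives partitions of width at most $24$. Since $\Lambda_1(k,24)\le33k$,
$$\frac{\beta\theta}{2}<\theta\log T\le\frac{33k\log N}{n}+\frac{\beta\theta\log24}{16}\le\Bigl(\frac{33}{140}+\frac15\Bigr)\beta\theta<\frac{\beta\theta}2,$$
a contradiction. ∎

## 5. Polynomial alphabets

We use the discrete entropic Brascamp–Lieb inequality. It comes from [CDKSY] and is stated and proved in the following form in [BCDZ].

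> Let $\pi_i$ be linear maps on a finite-dimensional $\mathbb F_q$-space $V$, and let $s_i\ge0$. If $\dim U\le\sum_is_i\dim\pi_i(U)$ for every subspace $U$, then $H(Y)\le\sum_is_iH(\pi_iY)$ for every random variable $Y\in V$.

We need a consequence whose hypothesis concerns only the whole space. It uses the critical-subspace idea of [BCCT].

**Lemma 12.** Let $U_1,\dots,U_n$ be subspaces of $V\ne0$ with $\sum_i\dim U_i\le\alpha\dim V$, where $\alpha<n$. There is a proper subspace $W\subsetneq V$ such that every random variable $Y\in V/W$ satisfies
$$\sum_iH\bigl(Y\mid Y\bmod(U_i+W)\bigr)\le\alpha H(Y).$$

*Proof.* Put $f(W)=\sum_i\dim(U_i\cap W)-\alpha\dim W$. Since $f(0)\ge f(V)$, some proper subspace $W$ maximizes $f$. Let $\pi_i:V/W\to V/(U_i+W)$ be the quotient maps.

For $W'\supseteq W$, the kernel of $\pi_i$ on $W'/W$ has dimension $\dim(U_i\cap W')-\dim(U_i\cap W)$. By maximality, these dimensions sum to at most $\alpha\dim(W'/W)$. So the Brascamp–Lieb inequality applies with $s_i=1/(n-\alpha)$. Rearranging it gives the claim. ∎

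*Proof of Theorem 3.* Put
$$K=\ell/\gamma>4,\qquad r_0=\lceil K\rceil,\qquad s=\lceil K^8\rceil,\qquad\alpha=(R+\gamma)n<n.$$
The hypotheses imply $s\le\gamma n/4$, $s^2\le q^{\gamma/4}$ and $2\ell\le q^{\gamma/2}$. Choose the forms $\lambda_i$ independently and uniformly. Consider the following two events.

**(a)** No $r_0$ linearly independent messages each agree with common lists of size $\ell$ in at least $\theta n$ coordinates.

Linearly independent messages have independent uniform codewords. As in [ZP, LiS], event (a) fails with probability at most
$$q^{kr_0+\ell n}\bigl((2\ell)^nq^{-\theta n}\bigr)^{r_0}\le q^{-\gamma n/2}.$$

**(b)** For every subspace $V\subseteq\mathbb F_q^k$ and all $v_1,\dots,v_s$ in one coset of $V$, the spaces
$$U_i=\operatorname{span}\{v_a-v_b:\lambda_i(v_a)=\lambda_i(v_b)\}$$
satisfy $\sum_i\dim U_i\le\alpha\dim V$.

By translation we may assume that all $v_a$ lie in $V$. If $\dim V=r$, there are at most $q^{kr+sr}$ choices of $V$ and the $v_a$. A failure is witnessed by choosing, for each $i$, at most $r$ independent differences annihilated by $\lambda_i$, with more than $\alpha r$ differences in total. So (b) fails with probability at most
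$$\sum_{r\ge1}q^{kr+sr}s^{2rn}q^{-\alpha r}\le\sum_{r\ge1}q^{-\gamma nr/2}\le2q^{-\gamma n/2}.$$

After conditioning on full rank, both events hold except with probability $6q^{-\gamma n/2}\le2^{-n}$. Assume that they hold.

Suppose that
$$L=\bigl\lfloor(2\ell/\theta)^{\theta/(\theta-R-\gamma)}\bigr\rfloor+1$$
messages each agree with lists $S_i$ in at least $\theta n$ coordinates. Note that $\log L\le1+K\log K\le K^2$. Let $P_i$ be the unrefined partitions of Lemma 11.

**Claim.** Let $A$ be a nonempty subset of these messages, let $X$ be uniform on $A$, and let $V=\operatorname{span}(A-A)$ have dimension $r$. Then
$$\sum_iH(X\mid P_i)\le\alpha H(X)+rnK^{-2}.\tag{13}$$

We induct on $r$. The case $r=0$ is trivial, and (a) gives $r\le r_0$. For $x\in A$, define $\xi_i(x)\in\mathbb F_q^k\oplus\mathbb F_q^{S_i}$ by
$$\xi_i(x)=\begin{cases}(x,\mathbf e_{\lambda_i(x)})&\text{if }\lambda_i(x)\in S_i,\\0&\text{otherwise,}\end{cases}$$
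where $\mathbf e_y$ denotes a standard basis vector. For each $i$, these vectors span a space of dimension at most $r+\ell$.

Sample $v_1,\dots,v_s$ independently and uniformly from $A$. Call $x$ *$i$-good* if $\xi_i(x)$ lies in the span of the $\xi_i(v_a)$. Let $\eta_i$ be the fraction of $A$ that is not $i$-good. Among any $s+1$ of the vectors $\xi_i(x)$, at most $r+\ell$ lie outside the span of the others. By exchangeability,
$$\mathbb E\eta_i\le\frac{r+\ell}{s+1}\le K^{-6}.$$
Fix a sample for which the average of the $\eta_i$ is at most $K^{-6}$, and define $U_i$ as in (b).

Suppose distinct $i$-good points $x,x'$ lie in the same part of $P_i$. Then $(x-x',0)$ is a combination of the nonzero $\xi_i(v_a)$ whose coefficients sum to zero within each fibre. Hence $x-x'\in U_i$. So on the $i$-good points, $P_i$ determines $X\bmod U_i$. The binary entropy of $\eta_i$ is at most $2\sqrt{\eta_i}$, and conditioning on goodness gives
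$$\sum_iH(X\bmod U_i\mid P_i)\le\sum_i\bigl(2\sqrt{\eta_i}+\eta_i\log L\bigr)\le n(2K^{-3}+K^{-4})\le nK^{-2}.$$

By (b), Lemma 12 supplies a subspace $W\subsetneq V$. Fix $x_0\in A$ and put $Y=(X-x_0)\bmod W$. Then
$$\begin{aligned}
\sum_iH(Y\mid P_i)&\le\sum_iH\bigl(Y\mid Y\bmod(U_i+W)\bigr)+\sum_iH(X\bmod U_i\mid P_i)\\
&\le\alpha H(Y)+nK^{-2}.
\end{aligned}$$
Each fibre of $Y$ lies in a coset of $W$. The induction hypothesis therefore gives
$$\sum_iH(X\mid Y,P_i)\le\alpha H(X\mid Y)+(r-1)nK^{-2}.$$
Adding the last two inequalities proves the claim.

Apply (13) to all $L$ messages. Since $r_0K^{-2}\le2/K\le\gamma\le\theta\log2$, Lemma 11 gives
$$\theta\log(\theta L/\ell)\le(R+\gamma)\log L+\theta\log2.$$
Thus $L\le(2\ell/\theta)^{\theta/(\theta-R-\gamma)}$, a contradiction. ∎

## 6. Lower bounds

### 6.1 The exponent, and the range in Theorem 2

The following box construction is standard; compare [CZ, LiS, HS]. Let $C$ be any linear $[n,k]$ code. Take positive integers $m$, $j<b$ and $s\le n$ with $js\le b(k-1)$, and assume $q>m^{2b}$.

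Assign $j$ indices from $[b]$ cyclically to each of $s$ coordinates, so that each index is used at most $k-1$ times. For each index $h$, choose a nonzero codeword $c_h$ that vanishes on its assigned coordinates. Choose independent random scalars $y_{h,a}$ for $a\in[m]$. Any two of the $m^b$ sums $\sum_hy_{h,a_h}c_h$ coincide with probability at most $1/q$, so for some choice they are all distinct. They take at most $m^{b-j}$ values at each of the $s$ coordinates.

- With $k=\lfloor Rn\rfloor$, $s=\lceil\theta n\rceil$ and $j/b$ just below $R/\theta$, this gives $L=\ell^{b/(b-j)}$. So the exponent $\theta/(\theta-R)$ cannot be lowered.
- With $k\ge2$, $s=n$, $j=1$, $b=\lceil n/(k-1)\rceil$ and $m=\lceil3/\theta\rceil$, it gives $L\ge3\ell/\theta$ for some $\ell=2^{O_\theta(n/k)}$. So the range in Theorem 2 is optimal up to the constant in the exponent.

### 6.2 The doubly exponential range

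**Proposition 13.** Let $h\ge2$, and let $C$ be a linear code of length $n$ and dimension at least $h$ over any field. For some $\ell$ with $2\le\ell\le2^{2^{8hn}}$, there are lists of size $\ell$ that agree with at least $\ell^{h/2}$ codewords in every coordinate.

*Proof.* Let $(g_{ij})$ be an $n\times h$ generator matrix of a subcode, and put $m=hn$. Define
$$A_0=\{0,1\},\qquad A_{s+1}=A_s\cup\bigcup_i(g_{i1}A_s+\dots+g_{ih}A_s).$$
Every element of $A_s$ is a polynomial in the $m$ matrix entries, of degree at most $s$, with integer coefficients between $0$ and $h^s$. Hence
$$\log_2|A_{8m}|\le\binom{9m}{m}(8m\log_2h+1)\le(9e)^m(8m^2+1)<2^{8m}.$$
So $|A_{s+1}|<|A_s|^2$ for some $s<8m$. Use $A_{s+1}$ as every list, and take the $|A_s|^h$ messages in $A_s^h$. ∎

Taking $h$ to be a large constant shows that no linear code of positive rate satisfies a fixed polynomial bound for all $\ell\le2^{2^{cn}}$, once $c$ is large enough.

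### 6.3 The Chen–Zhang conjecture

Chen and Zhang [CZ, Conjecture 3.6] conjectured the following for integers $\ell,a\ge2$ and rates $R\le(a-1)/a$. Sufficiently long folded Reed–Solomon codes with sufficiently large folding are $(\rho-\varepsilon,\ell,\ell^a-1)$-list recoverable, where
$$\rho=(1-\ell^{1-a})\Bigl(1-\frac{aR}{a-1}\Bigr).$$
The zero-error case was proved in [BCDZ], and the general case is listed as open in [CCSZ].

**Proposition 14.** The conjecture is false for $\ell=8$, $a=2$ and $R=1/15$.

*Proof.* Here $\rho=91/120>3/4$. Take a large $n$ divisible by $16$, and divide the coordinates into $16$ equal blocks. The code is $\mathbb F_q$-linear and has rate greater than $1/16$. So for each block $h$, some nonzero codeword $c_h$ vanishes on it.

Divide the blocks into four groups of four. For each group $I$, form the cube
$$\Bigl\{w_I+\sum_{h\in I}x_hy_hc_h:\ x\in\{0,1\}^I\Bigr\}.$$
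Since $q>n$ is large, random codewords $w_I$ and random scalars $y_h$ make all $64$ words distinct with positive probability.

On every coordinate of its own group, a cube takes at most $8$ values. Use these values as the lists. All $64$ codewords then agree with the lists on at least $n/4$ coordinates, so the code is not $(3/4,8,63)$-list recoverable. ∎
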